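\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Universal bounds]{Universal Bounds for the Singularities of Generic Level Set Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10; Secondary 49Q20.}

\begin{document}

\begin{abstract}
We show that, in every dimension, a generic level set flow has at each point a blow-up that belongs to a compact family of shrinkers depending only on the dimension. These shrinkers are embedded, they are smooth away from a set of codimension seven, and their Gaussian areas (counted without multiplicity) are at most a dimensional constant. Nothing is assumed about the entropy of the initial hypersurface. The area bound comes from a new inequality: the Gaussian area of an embedded shrinker is at most a dimensional constant times the top eigenvalue of its stability operator.
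\end{abstract}

\maketitle

\section{Introduction}

The singularities of mean curvature flow are modeled on {\bf shrinkers}, that is, on hypersurfaces that move by scaling. There are far too many shrinkers to classify. Already in $\RR^3$, there are embedded shrinkers of arbitrarily large Gaussian area~\cite{SZ}, and they occur as singularities of closed embedded surfaces~\cite{LZ}. In higher dimensions, the shrinkers that occur are a priori only varifolds.

Huisken conjectured that for generic initial data, only spheres and cylinders occur~\cite{Ilm03}. The corresponding stability theory is due to Colding and Minicozzi~\cite{CM12}. In $\RR^3$, the conjecture follows from the work of Chodosh, Choi, Mantoulidis, and Schulze~\cite{CCMS,CCS} and of Bamler and Kleiner~\cite{BK}. It was proved in~\cite{CMS} for hypersurfaces of entropy at most $2$ in $\RR^4$ and $\RR^5$, and under a stronger entropy bound in $\RR^6$. Smoothness of the support of tangent flows in higher dimensions is also known under an a priori $L^n$ bound on the curvature~\cite{HanWang}. These higher dimensional results assume a bound on the complexity of the flow.

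The conjecture predicts that no such assumption is needed: however complicated the initial hypersurface is, a small perturbation should leave only singularity models of bounded complexity. In this paper we prove such a bound in every dimension.

\begin{theorem}\label{main-theorem}
Let $n\ge2$, and let $f:\RR^{n+1}\to\RR$ be a smooth function that tends to $\infty$ at infinity. For almost every $s$, there is an integral Brakke flow starting from $M=f^{-1}(s)$ whose spacetime support is the level set flow of $M$, and that has the following property. At every point of the support with $t>0$, there is a tangent flow given at negative times by $\sqrt{-t}\,\Sigma$ with a constant multiplicity, where
\begin{enumerate}[\upshape (1)]
\item $\Sigma$ is a connected, embedded shrinker whose singular set has dimension at most $n-7$ (and is empty if $n\le 6$), and
\item the Gaussian area of $\Sigma$ is at most a constant $C(n)$ that depends only on $n$.
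\end{enumerate}
\end{theorem}

Every closed embedded hypersurface is a regular level set of such a function, so the theorem applies to a $C^\infty$-dense set of initial hypersurfaces. The shrinkers $\Sigma$ range over a compact family that depends only on $n$ (Corollary~\ref{compactness-corollary}). Furthermore, with a larger constant the conclusion holds at most scales (Theorem~\ref{generic-theorem}). By the examples mentioned above, and by uniqueness of asymptotically conical tangent flows~\cite{CS}, one cannot replace ``almost every $s$'' by ``every regular value $s$'', even for $n=2$.

Theorem~\ref{main-theorem} falls short of Huisken's conjecture. We do not identify the shrinkers, we do not control every tangent flow, and we do not bound the multiplicity. Thus the theorem concerns blow-ups of the level set flow as a set. At points where the multiplicity is one, it says that the Gaussian density is at most $C(n)$.

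The proof has two halves. By the avoidance principle~\cite{Ilm94,HW}, the flows of different level sets cannot approach each other. On the other hand, they cannot separate very fast on average, because together they fill a bounded volume. Infinitesimally, this means that a generic level set carries a positive Jacobi field that is bounded below and integrable. Near any point, that field therefore grows at most like a power of the scale, and the power depends only on $n$. We show that this forces a tangent flow to be regular, and that it bounds the top eigenvalue $\mu(\Sigma)$ of the stability operator. In the other half of the proof, we show that the Gaussian area $F(\Sigma)$ of any embedded shrinker satisfies
\[
   F(\Sigma)\le C(n)\,\mu(\Sigma).
\]
Since $\mu(\Sigma)$ measures the order to which the level set function vanishes, this resembles the bounds for nodal sets in terms of vanishing order~\cite{DF}.

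The approximation by graphs that we use is due to Evans and Spruck~\cite{ES1}, who proved that almost every level set is a unit density Brakke flow~\cite{ES4}. That $\mu(\Sigma)$ governs the separation of nearby flows is a central idea in~\cite{CCMS,CMS}; see also~\cite{CM26}. Our area bound combines the curvature estimate of Schoen, Simon, and Yau~\cite{SSY} with the two-point function of Andrews~\cite{Andrews} and Brendle~\cite{Brendle}. (See~\cite{Niu} for a recent use of that function on hypersurfaces of constant mean curvature.) The usual inequality for the two-point function has an error term $|A|^2$ that is too large for our purposes. We remove it by replacing the Laplacian with an operator whose coefficients depend on the curvature.

The paper is organized as follows. Section~\ref{definitions-section} contains the definitions, and Section~\ref{regularity-section} the regularity theory that we need. In Sections~\ref{curvature-section} and~\ref{area-section}, we prove the area bound for shrinkers and deduce a compactness theorem. In Section~\ref{crossing-section}, we show that embedded hypersurfaces with bounded total curvature cannot converge to crossing sheets. In Section~\ref{jacobi-section}, we relate the growth of a Jacobi field to the tangent flows. Theorem~\ref{main-theorem} is proved in Section~\ref{generic-section}.

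\section{Basic Definitions}\label{definitions-section}

Until Section~\ref{generic-section}, we consider $m$-dimensional hypersurfaces and varifolds in $\RR^{m+1}$, where $m\ge2$. If $\nu$ is a local unit normal, we define the shape operator $A$ by $D_v\nu=-Av$. Thus the mean curvature vector is $\vec H=H\nu$, where $H=\tr A$. We let
\[
  \rho(x)=(4\pi)^{-m/2}e^{-|x|^2/4},\qquad
  \Div_\rho Y=\Div Y-\tfrac12x\cdot Y,\qquad \Ll=\Div_\rho\nabla .
\]
The {\bf Gaussian area} of a varifold $V$ is $F(V)=\int\rho\,d\|V\|$.

We say that $V$ is {\bf $F$-stationary} if it has bounded area ratios and is stationary for $F$, or, equivalently, for the metric $g=e^{-|x|^2/(2m)}\delta$. If $V$ is also integral and nonzero, then Huisken's monotonicity formula~\cite{Huisken,Ilm95}, applied to the flow $\sqrt{-t}\,V$, gives
\begin{equation}\label{area-ratios}
  F(V)\ge1,\qquad \|V\|(\BB(x,r))\le C(m)F(V)\,r^m .
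\end{equation}
As usual, $\reg V$ is the set of points near which the support of $V$ is a smooth embedded hypersurface, and $\sing V$ is the rest of the support. The {\bf top eigenvalue} $\mu(V)$ is the least $\mu\in[-\infty,\infty]$ such that
\begin{equation}\label{mu-definition}
  \int\left((|A|^2+\tfrac12)\zeta^2-|\nabla\zeta|^2\right)\rho\,d\|V\|
  \le\mu\int\zeta^2\rho\,d\|V\|
\end{equation}
for all nonzero $\zeta\in C^1_c(\reg V)$. (This is minus the first eigenvalue in~\cite{CM12,CMS}.)

\begin{definition}
A {\bf shrinker} is a hypersurface $\Sigma=\reg V$, where $V$ is a nonzero $F$-stationary integral varifold with $\dim\sing V\le m-7$. A set of negative dimension is understood to be empty. We write $|\Sigma|$ for the associated multiplicity-one varifold, and $F(\Sigma)$ and $\mu(\Sigma)$ for $F(|\Sigma|)$ and $\mu(|\Sigma|)$.
\end{definition}

Thus shrinkers are embedded, and they satisfy $H=-\frac12x\cdot\nu$. By~\eqref{area-ratios} and the usual covering argument, there are compactly supported Lipschitz functions $\zeta_k:\Sigma\to[0,1]$ with
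\begin{equation}\label{cutoffs}
  \zeta_k\to1\ \text{almost everywhere},\qquad \int_\Sigma|\nabla\zeta_k|^4\rho\to0 .
\end{equation}
In particular, $\mu(\Sigma)\ge\frac12$.

A {\bf book} is a cone supported on finitely many half-hyperplanes with a common boundary (the {\bf spine}), but not supported in a single hyperplane. A {\bf book point} of a varifold is a point at which some tangent cone is a book.

\section{Regularity}\label{regularity-section}

We use the theory of stable hypersurfaces in the following form.

\begin{theorem}[Schoen--Simon~\cite{SS}, Wickramasekera~{\cite[\S18]{Wic}}]\label{stable-theorem}
Consider the stationary integral $k$-varifolds in a Riemannian $(k+1)$-manifold whose regular parts are stable and whose book points form an $\Hh^{k-1}$-null set.
\begin{enumerate}[\upshape (i)]
\item The singular set of such a varifold has dimension at most $k-7$.
\item A point at which some tangent cone is supported in a hyperplane is regular.
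\item A sequence of such varifolds with locally bounded mass has a subsequence that converges to such a varifold. Away from the singular set of the limit, the convergence is smooth, possibly with multiplicity.
\end{enumerate}
\end{theorem}

The hypothesis in~\cite{Wic} is that there is no singular point near which the support consists of $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Our hypothesis implies that one. Indeed, stationarity and the Hopf boundary point lemma show that every point of such a common boundary would be a book point.

\begin{theorem}\label{regularity-theorem}
Let $V$ be a nonzero $F$-stationary integral varifold such that $\mu(V)<\infty$ and such that the set of book points is $\Hh^{m-1}$-null. Then $V=q|\Sigma|$, where $q$ is a positive integer and $\Sigma$ is a connected shrinker. If an open ball is disjoint from $\overline\Sigma$, then every point of $\overline\Sigma$ on its boundary belongs to $\Sigma$.
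\end{theorem}

\begin{proof}
The varifold $V\times\RR$ is stationary for the metric $g+dz^2$. Up to a constant factor, the second variation of its regular part in the direction $\zeta\nu$ is
\[
 \iint\left(|\nabla\zeta|^2-(|A|^2+\tfrac12)\zeta^2
   +e^{-|x|^2/(2m)}|\partial_z\zeta|^2\right)\rho\,d\|V\|\,dz .
\]
Let $J$ be an interval. If $\zeta$ is supported in $\BB(0,R)\times J$, this is at least
\[
  \left(\pi^2|J|^{-2}e^{-R^2/(2m)}-\mu(V)\right)\iint\zeta^2\rho\,d\|V\|\,dz .
\]
Thus Theorem~\ref{stable-theorem} applies to $V\times\RR$ in $\BB(0,R)\times J$ if $J$ is short. Consequently, $\dim\sing V\le m-7$. A stationary cone in a halfspace is supported in a hyperplane, so the last assertion follows from Theorem~\ref{stable-theorem}(ii).

Since $\sing V$ is so small, each component of $\reg V$ defines an $F$-stationary varifold. The supports of any two such varifolds intersect~\cite[Corollary~C.4]{CCMS}, and their intersection cannot be $\Hh^{m-2}$-null~\cite[Theorem~A]{Ilm96}. But the closures of distinct components meet only in $\sing V$. Hence $\reg V$ is connected, and the multiplicity is constant by the constancy theorem.
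\end{proof}

\section{A Curvature Estimate}\label{curvature-section}

In this section and the next, $\Sigma$ is a shrinker with $\mu=\mu(\Sigma)<\infty$, and $C$ denotes constants that depend only on $m$. We recall from~\cite[\S10]{CM12} that
\begin{gather}
  \tfrac12\Ll|A|^2=|\nabla A|^2+\tfrac12|A|^2-|A|^4,\label{simons}\\
  \left(1+\tfrac2{m+1}\right)|\nabla|A||^2\le|\nabla A|^2+2|\nabla H|^2 .\label{kato}
\end{gather}
Also, $|\nabla H|\le\frac12|x||A|$, as one sees by differentiating the equation $H=-\frac12x\cdot\nu$.

\begin{lemma}\label{curvature-lemma}
Let $Q=|A|^4+|\nabla A|^2+|x|^2|A|^2$. Then
\[
   \int_\Sigma Q\rho\le C\mu^2F(\Sigma).
\]
\end{lemma}

\begin{proof}
Multiplying~\eqref{simons} by $\zeta^2\rho$ and integrating gives
\[
 \int|\nabla A|^2\zeta^2\rho\le
 \int\left(|A|^4\zeta^2-2|A|\zeta\,\nabla|A|\cdot\nabla\zeta\right)\rho .
\]
Using $|A|\zeta$ as a test function in~\eqref{mu-definition} gives
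\[
 \int|A|^4\zeta^2\rho\le\int\left(|\nabla|A||^2\zeta^2+2|A|\zeta\,\nabla|A|\cdot\nabla\zeta
   +|A|^2(|\nabla\zeta|^2+\mu\zeta^2)\right)\rho .
\]
Adding these and using~\eqref{kato}, we obtain a bound for $\int|\nabla|A||^2\zeta^2\rho$. Substituting that bound back into the two inequalities yields
\[
 \int(|A|^4+|\nabla A|^2)\zeta^2\rho\le
 C\int|A|^2\left(|\nabla\zeta|^2+(\mu+|x|^2)\zeta^2\right)\rho .
\]
Now replace $\zeta$ by $\zeta_k^2$, with $\zeta_k$ as in~\eqref{cutoffs}. By Young's inequality,
\[
  \int Q\zeta_k^4\rho\le C\int\left(|\nabla\zeta_k|^4+\mu^2+|x|^4\right)\rho .
\]
Since $\int|x|^4\rho\le CF(\Sigma)$ by~\eqref{area-ratios}, and since $\mu\ge\frac12$, the lemma follows by letting $k\to\infty$.
\end{proof}

\section{The Area Bound}\label{area-section}

For $x\in\Sigma$, let $R(x)$ be the largest radius such that both open balls of that radius tangent to $\Sigma$ at $x$ are disjoint from $\overline\Sigma$. Thus
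\begin{equation}\label{two-point}
  \frac1{R(x)}=\sup_{y\in\overline\Sigma\setminus\{x\}}
     \frac{2|(y-x)\cdot\nu(x)|}{|y-x|^2}.
\end{equation}
A shrinker of large area must have $R$ small at most points. Where $R$ is small and the curvature is not large, $R$ is approximately a positive Jacobi field, and no shrinker carries such a field. The following proposition makes this quantitative.

\begin{proposition}\label{key-proposition}
Let $\eta=\eta(m)\in(0,\frac12)$ be sufficiently small. For $\eps\in(0,1]$, let
\[
   r=\min\{R,\ \eta/|A|,\ \eps\}.
\]
Then
\[
   \int_{\{r<\eps\}}\rho\le C\eps^2\int_\Sigma Q\rho .
\]
\end{proposition}

\begin{proof}
Until $\eta$ is chosen, the constants $C$ do not depend on it.

The quotient in~\eqref{two-point} is at most $|A|(x)+o(1)$ as $y\to x$, locally uniformly in $x$. Thus points $y$ close to $x$ do not contribute to
\[
  1/r=\max\{1/R,\ |A|/\eta,\ 1/\eps\}.
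\]
It follows that $1/r$ is locally a supremum of functions with uniform $C^2$ bounds. Therefore $\psi=\log r$ is locally semiconcave, and is twice differentiable almost everywhere.

Fix a smooth function $\chi_0:[0,1]\to[0,1]$ that is $1$ on $[0,\frac14]$ and $0$ on $[\frac12,1]$. Let
\[
   \chi=\chi_0(r|A|/\eta),\qquad B=(I+\chi rA)^2 .
\]
(Here $rA$ depends on the choice of $\nu$, but we never use both sides at once: see the remark at the end of the proof.) Then $B$ is locally Lipschitz, $\frac12\le B\le2$ if $\eta$ is small, and
\begin{equation}\label{B-bounds}
  |B-I|\le Cr|A|,\qquad |\nabla B|\le C\left(r|\nabla A|+\eta|\nabla\psi|\right).
\end{equation}
In the argument that follows, we fix a global unit normal $\nu$, and we let $R$ refer only to the ball on the side of $\nu$. That is, we drop the absolute value in~\eqref{two-point}. We claim that at almost every point of $\{r<\eps\}$,
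\begin{equation}\label{key-inequality}
  \Div_\rho(B\nabla\psi)\le-\tfrac12-\tfrac14|\nabla\psi|^2+C\eta^{-2}\eps^2Q .
\end{equation}
Let $x$ be a point at which $\psi$ is twice differentiable and $B$ is differentiable.

{\bf Case 1}: $r=\eta/|A|<\eps$ at $x$. Then $B=I$ near $x$, and $\log(\eta/|A|)$ touches $\psi$ from above at $x$. By~\eqref{simons},
\[
 \Ll\psi+\tfrac14|\nabla\psi|^2\le-\tfrac12+|A|^2+2\frac{|\nabla A|^2}{|A|^2}.
\]
Since $1/|A|\le\eps/\eta$, this gives~\eqref{key-inequality}.

{\bf Case 2}: $r=R<\min\{\eta/|A|,\eps\}$ at $x$. Then the supremum defining $1/R(x)$ is attained at a point $y\ne x$. By Theorem~\ref{regularity-theorem}, $y\in\Sigma$. Let
\[
  c=x+r\nu,\qquad e=(c-y)/r,\qquad a=e\cdot\nu .
\]
Thus $e$ is a unit normal to $\Sigma$ at $y$, and $-1\le a<1$. Let $e^T$ be the projection of $e$ to $T_x\Sigma$.

Move $x$ and $y$ along geodesics with initial velocities $v$ and $\tilde v$, and let $r$, $\nu$, and $c$ vary with $x$. The quantity $|c-y|^2-r^2$ is nonnegative, and it vanishes initially. At the initial time,
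\begin{align*}
 c'&=(I-rA)v+r'\nu,\\
 c''&=\left(Av\cdot v-r|Av|^2+r''\right)\nu-2r'Av-r(\nabla_vA)v .
\end{align*}
The first derivative test gives $e\cdot c'=r'$. Hence
\begin{equation}\label{first-order}
  e^T=(1-a)(I-rA)^{-1}\nabla r,
  \qquad\text{so}\qquad \frac{1+a}{1-a}\le C|\nabla r|^2 .
\end{equation}
Also, the vector $c'-r'e$ lies in $T_y\Sigma$, depends linearly on $v$, and has the same length as $(I-rA)v$. Thus it equals $O(I-rA)v$ for a linear isometry $O:T_x\Sigma\to T_y\Sigma$. The second derivative test now reads
\begin{equation}\label{second-order}
  0\le\frac1r\,|O(I-rA)v-\tilde v|^2+e\cdot c''-e\cdot y''-r'' .
\end{equation}
Let $e_i$ be an orthonormal basis of eigenvectors of $A$ at $x$, with eigenvalues $\lambda_i$. Put $s_i=r\lambda_i$ and $b_i=1+\chi s_i$. We apply~\eqref{second-order} with $v=b_ie_i$ and $\tilde v=Oe_i$, and we sum over $i$. The shrinker equation at $y$ and at $x$ gives
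\[
 -\sum_i e\cdot y''=\tfrac12\,y\cdot e=\tfrac12\,x\cdot e^T-aH-\tfrac12(1-a)r .
\]
Therefore
\begin{equation}\label{summed}
 (1-a)\left(\tr(B\nabla^2r)+\tfrac r2\right)\le
  P+e^T\cdot\Big(\tfrac12x-2AB\nabla r-r\sum_ib_i^2(\nabla_{e_i}A)e_i\Big),
\end{equation}
where
\begin{align*}
 P&=\frac1r\sum_i\left(b_i(1-s_i)-1\right)^2+a\sum_i\lambda_i\left(b_i^2(1-s_i)-1\right)\\
  &\le r|A|^2\left((1-\chi)^2+a(2\chi-1)+C\eta\right).
\end{align*}
Take $\eta$ so small that $C\eta\le1$ here. If $\chi=1$, then $P\le(1+a)r|A|^2$. If $\chi<1$, then $P\le3r|A|^2$ and $r|A|\ge\eta/4$. In either case, by~\eqref{first-order},
\[
  \frac P{1-a}\le Cr|A|^2|\nabla r|^2+C\eta^{-2}r^3|A|^4 .
\]
Now divide~\eqref{summed} by $(1-a)r$. Note that
\[
  r^{-1}\tr(B\nabla^2r)=\tr(B\nabla^2\psi)+B\nabla\psi\cdot\nabla\psi .
\]
Using~\eqref{B-bounds}, \eqref{first-order}, and $r|A|\le\eta$, we obtain
\begin{align*}
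 \Div_\rho(B\nabla\psi)\le{}&-\tfrac12-(\tfrac12-C\eta)|\nabla\psi|^2\\
   &+Cr\left(|\nabla A|+|x||A|\right)|\nabla\psi|+C\eta^{-2}r^2|A|^4 .
\end{align*}
If $\eta$ is small, then~\eqref{key-inequality} follows by Young's inequality. We now fix $\eta$.

At almost every point of $\{r=\eps\}$, we have $\nabla\psi=0$ and $\nabla^2\psi\le0$. The singular part of the measure $\nabla^2\psi$ is negative semidefinite, and $B$ is positive definite and locally Lipschitz. Thus, in the sense of distributions on $\Sigma$,
\[
 \Div_\rho(B\nabla\psi)\le-\tfrac12\,\mathbf 1_{\{r<\eps\}}-\tfrac14|\nabla\psi|^2+C\eps^2Q .
\]
Multiply by $\zeta_k^2\rho$, integrate by parts, and absorb the cross term into the term $\frac14|\nabla\psi|^2$. This gives
\[
  \int_{\{r<\eps\}}\zeta_k^2\rho\le C\eps^2\int Q\rho+C\int|\nabla\zeta_k|^2\rho .
\]
Letting $k\to\infty$ proves the desired estimate for the ball on the side of $\nu$.

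Finally, we remark on the choice of side. A global unit normal exists because $|\Sigma|$ has no boundary mod $2$ (its singular set being $\Hh^{m-1}$-null), and so bounds a region in $\RR^{m+1}$. The set $\{r<\eps\}$ in the statement of the proposition is the union of the corresponding sets for $\nu$ and for $-\nu$. Adding the two estimates completes the proof.
\end{proof}

\begin{theorem}[Area Bound]\label{area-theorem}
If $\Sigma$ is a shrinker in $\RR^{m+1}$, then
\[
    F(\Sigma)\le C(m)\,\mu(\Sigma).
\]
\end{theorem}

\begin{proof}
We may assume that $\mu<\infty$. Let $r$ be as in the statement of Proposition~\ref{key-proposition}, and let $G=\{r=\eps\}$. Since $R\ge\eps$ on $G$, the map $(x,t)\mapsto x+t\nu(x)$ is injective on $G\times(-\eps,\eps)$. Since $\eps|A|\le\eta$ on $G$, its Jacobian is at least $\frac12$ if $\eta$ is small. Also,
\[
  \rho(x+t\nu)+\rho(x-t\nu)\ge2e^{-t^2/4}\rho(x).
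\]
Since the integral of $\rho$ over $\RR^{m+1}$ is $\sqrt{4\pi}$, we conclude that $\int_G\rho\le C/\eps$. By Proposition~\ref{key-proposition} and Lemma~\ref{curvature-lemma},
\[
   F(\Sigma)\le C/\eps+C\eps^2\mu^2F(\Sigma).
\]
Now let $\eps$ be a small dimensional constant times $1/\mu$.
\end{proof}

\begin{remark}
Embeddedness is essential. A union of $k$ hyperplanes through the origin has $A=0$ and Gaussian area $k$.
\end{remark}

The following compactness theorem, unlike the one for surfaces in~\cite{CM12b}, assumes no bound on area or on topology.

\begin{corollary}\label{compactness-corollary}
For each $\mu_0<\infty$, the set of shrinkers in $\RR^{m+1}$ with $\mu\le\mu_0$ is compact with respect to varifold convergence. The convergence is smooth, with multiplicity one, away from the singular set of the limit. In particular, if $m\le6$, then the set is compact in $C^\infty_{\rm loc}$.
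\end{corollary}

\begin{proof}
Let $\Sigma_j$ be a sequence of such shrinkers. By Theorem~\ref{area-theorem} and~\eqref{area-ratios}, a subsequence converges to a nonzero $F$-stationary integral varifold $V$. Apply Theorem~\ref{stable-theorem}(iii) to $\Sigma_j\times\RR$, as in the proof of Theorem~\ref{regularity-theorem}. We see that $\dim\sing V\le m-7$ and that the convergence is smooth on $\reg V$. Hence $\mu(V)\le\mu_0$, and $V=q|\Sigma|$ for a connected shrinker $\Sigma$.

Suppose that $q>1$. Normalize the distance between the two outermost sheets to be $1$ at some point. By the Harnack inequality, a subsequence converges to a positive solution of $\Ll v+(|A|^2+\frac12)v=0$ on $\Sigma$. This implies that $\mu(\Sigma)\le0$, which is impossible.
\end{proof}

\section{Limits of Embedded Hypersurfaces}\label{crossing-section}

\begin{lemma}\label{crossing-lemma}
Let $S_j$ be properly embedded, oriented hypersurfaces with boundary in $\RR^{m+1}$ that converge as varifolds to $V$. Suppose that for every ball $U$,
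\[
  \Hh^{m-1}(U\cap\partial S_j)\to0\qquad\text{and}\qquad
  \sup_j\int_{U\cap S_j}|A|^2<\infty .
\]
Then the set of book points of $V$ is $\Hh^{m-1}$-null.
\end{lemma}

\begin{proof}
We may assume that the measures $|A|^2\,d\Hh^m$ on $S_j$ converge to a Radon measure $\alpha$. Outside a set of $\sigma$-finite $\Hh^{m-2}$-measure, $\alpha(\BB(p,r))=o(r^{m-2})$ as $r\to0$. Suppose that such a point $p$ is a book point. By rescaling and taking a diagonal sequence, we reduce to the case in which $V$ is a book with spine $Z$, and in which $\int_{U\cap S_j}|A|^2\to0$ for every ball $U$.

We may also assume that the $S_j$ converge as oriented varifolds. Choose linearly independent unit vectors $\nu_1$ and $\nu_2$, each of which is the oriented normal of the limit on a set of positive mass in $\BB(0,1)$. These vectors are perpendicular to $Z$. Let $\delta>0$ be small compared with the angles between the distinct normals to $V$, and let
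\[
   h_k=|\nu-\nu_k|^2+(x\cdot\nu_k)^2\qquad(k=1,2).
\]
On $\{h_k\le4\delta^2\}$, we have $|\nabla h_k|\le C(|A|+|\nu-\nu_k|)$. The integral of the right side over that set tends to $0$ in $\BB(0,5)$. By the coarea formula, we can choose $\delta_j\in(\delta,2\delta)$ so that the boundary of
\[
   S_j^k=S_j\cap\{h_k\le\delta_j^2\}
\]
has measure tending to $0$ in $\BB(0,5)$. Note that $S^1_j$ and $S^2_j$ are disjoint.

Consider the multiplicity of the orthogonal projection from $S^k_j$ to the hyperplane $\nu_k^\perp$. On the ball of radius $2$, it is a nonnegative, integer-valued function. Its total variation tends to $0$, and its integral stays bounded away from $0$. By the relative isoperimetric inequality, it is positive outside a set whose measure tends to $0$. Also, the projection of $\BB(0,5)\cap\partial S^k_j$ to $Z$ has measure tending to $0$.

Thus, for large $j$, there is a point $y\in Z\cap\BB(0,1)$ with the following property. For $k=1,2$, the unit disk centered at $y$ in the $2$-plane $y+Z^\perp$ misses $\partial S^k_j$, and it contains a point of $S_j^k$ within distance $3\delta$ of $y$. The disk meets $S^k_j$ transversally, in curves nearly perpendicular to $\nu_k$. The curve through that point therefore crosses the whole disk while staying within distance $2\delta$ of the diameter perpendicular to $\nu_k$. The two curves so obtained must intersect, a contradiction.
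\end{proof}

\section{Jacobi Fields and Tangent Flows}\label{jacobi-section}

\begin{definition}
A {\bf marked flow} is a smooth mean curvature flow $t\in[0,\infty)\mapsto\Gamma(t)$ of properly embedded, oriented hypersurfaces, together with a solution $\phi\ge1$ of the Jacobi equation
\[
   \partial_t\phi=\Delta\phi+|A|^2\phi .
\]
We require that $|A|$, $\phi$, $|\nabla\phi|$, and the area ratios be bounded on bounded time intervals.
\end{definition}

The {\bf rescaled flow} about a point $(x_0,t_0)$ with $t_0>0$ is
\[
  \widetilde\Gamma(\tau)=e^{\tau/2}\left(\Gamma(t_0-e^{-\tau})-x_0\right),
\]
and similarly for Brakke flows. Its normal velocity is $S=\vec H+\frac12x^\perp$. We regard $w=\log\phi\ge0$ as a function on the rescaled flow, without changing its values. Then
\[
   \partial_\tau w=\Ll w+|\nabla w|^2+|A|^2 .
\]
Consequently, if $\Psi:\RR\to\RR$ is smooth, and if $\zeta\in C^1_c(\RR^{m+1})$ or $\zeta\equiv1$, then
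\begin{equation}\label{evolution}
\begin{aligned}
 \frac d{d\tau}\int\Psi(w)\zeta^2\rho
 ={}&\int\Psi'(w)\left(|A|^2\zeta^2+|\zeta\nabla w-\nabla\zeta|^2-|\nabla\zeta|^2\right)\rho\\
   &-\int\Psi''(w)|\nabla w|^2\zeta^2\rho\\
   &+\int\Psi(w)\left(2\zeta\,D\zeta\cdot S-\zeta^2|S|^2\right)\rho .
\end{aligned}
\end{equation}
The case $\Psi\equiv\zeta\equiv1$ is Huisken's monotonicity formula.

The {\bf upper density} of a measurable set $E\subset\RR$ is $\limsup_{L\to\infty}|E\cap[0,L]|/L$.

\begin{theorem}\label{jacobi-theorem}
Let $(\Gamma_i,\phi_i)$ be marked flows with uniformly bounded area ratios that converge to a Brakke flow $\Mm$. Rescale about a point $(x_0,t_0)$ in the support of $\Mm$ with $t_0>0$. Suppose that there are constants $\kappa>0$, $C$, and $\tau_0$ such that
\begin{equation}\label{growth}
   \int_\tau^{\tau+1}\!\int_{\widetilde\Gamma_i}\phi_i\,\rho\le Ce^{\kappa\tau}
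   \qquad\text{for all $i$ and all $\tau\ge\tau_0$.}
\end{equation}
Let $E$ be a set of upper density at least $\theta>0$. Then there are times $\tau_j\in E$ tending to infinity such that $\widetilde\Mm(\tau_j)$ converges to $q|\Sigma|$, where $q$ is a positive integer and $\Sigma$ is a connected shrinker with
\[
    \mu(\Sigma)\le\frac\kappa\theta+\frac12 .
\]
\end{theorem}

\begin{proof}
Let $\Theta\ge1$ be the Gaussian density of $\Mm$ at $(x_0,t_0)$. Let $L\to\infty$ along a sequence for which $|E\cap[0,L]|\ge(\theta-o(1))L$. All limits are taken along this sequence, and we pass to subsequences without comment. Constants may now depend on the flows, but not on $L$.

{\bf Step 1}: Choice of a time interval.
Let
\[
  \delta=F(\widetilde\Mm(\sqrt L))-\Theta+1/L .
\]
Thus $\delta\to0$. Choose $T\le\sqrt L$ so that $T\to\infty$ and $T\delta\to0$. Divide $[\sqrt L,L]$ into intervals of length $T$, discarding a remainder. At least $(\theta-o(1))L/T$ of the intervals meet $E$. Select a time of $E$ in each of them.

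Now choose $i=i(L)$ so large that $\widetilde\Gamma=\widetilde\Gamma_i$ is within $1/L$ of $\widetilde\Mm$ at the selected times (in some fixed metric for weak convergence of measures), and so that their Gaussian areas differ by at most $1/(2L)$ at the times $\sqrt L$ and $L+1$. Then $F(\widetilde\Gamma(\tau))=\Theta+o(1)$ between those two times, and
\[
   \int_{\sqrt L}^{L+1}\!\!\int|S|^2\rho\le\delta .
\]

By~\eqref{growth} and Jensen's inequality, there is a time $\tau^*\in[L,L+1]$ at which $\int w\rho\le(\kappa\Theta+o(1))L$. Let $W=4\kappa L$. Apply~\eqref{evolution} on $[\sqrt L,\tau^*]$ with $\zeta\equiv1$, and with a concave, nondecreasing $\Psi\le W+1$ such that $\Psi(w)=w$ for $w\le W$. This gives
\[
  \int_{\sqrt L}^{L}\int_{\{w\le W\}}\left(|A|^2+|\nabla w|^2\right)\rho
  \le(\kappa\Theta+o(1))L+(W+1)\delta=(\kappa\Theta+o(1))L .
\]
Hence one of the intervals that meet $E$, which we call $I$, satisfies
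\begin{equation}\label{energy}
  \frac1T\int_I\int_{\{w\le W\}}\left(|A|^2+|\nabla w|^2\right)\rho\le\frac{\kappa\Theta}\theta+o(1).
\end{equation}
By the Cauchy--Schwarz inequality and by~\eqref{growth}, we also have
\begin{equation}\label{errors}
  \int_I\int\left(|S|+|S|^2\right)\rho\to0,\qquad
  \int_I\int_{\{w\ge W/2\}}\rho\le CTe^{-\kappa L}.
\end{equation}

Call a time in $I$ {\bf good} if, at that time,
\[
 \int|S|^2\rho\le\frac1T,\qquad \int_{\{w\ge W/2\}}\rho\le\frac1T,\qquad
 \int_{\{w\le W\}}\left(|A|^2+|\nabla w|^2\right)\rho\le\sqrt T .
\]
The other times form a set of measure $o(T)$. By~\eqref{evolution} (with $\Psi\equiv1$) and~\eqref{errors}, the area measures of $\widetilde\Gamma(\tau)$ converge to a single limit, uniformly for $\tau\in I$. By Allard's compactness theorem~\cite{Allard}, that limit is the measure of an $F$-stationary integral varifold $V$ with $F(V)=\Theta$, and $\widetilde\Gamma(\tau)$ converges to $V$ as a varifold along every sequence of good times. At the time of $E$ selected in $I$, the flow $\widetilde\Mm$ also converges to $V$. It remains to analyze $V$.

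{\bf Step 2}: The book points of $V$ form an $\Hh^{m-1}$-null set.
At a good time, $\int_{\{w\le W\}}|\nabla w|\rho\le CT^{1/4}$. By the coarea formula, there is an $a\in[W/2,\,W/2+T]$ such that the numbers $a-kT$ are regular values of $w$ and
\begin{equation}\label{cuts}
   \sum_{k\ge0}\int_{\{w=a-kT\}}\rho\,d\Hh^{m-1}\le CT^{-3/4}.
\end{equation}
By~\eqref{energy}, we can choose good times at which $\int_{\{w\le W\}}|A|^2\rho$ is bounded. At those times, the hypersurfaces $\{w\le a\}$ converge to $V$ and satisfy the hypotheses of Lemma~\ref{crossing-lemma}.

{\bf Step 3}: The values of $w$ cluster in boundedly many intervals of length $T$.
At a good time, the levels in~\eqref{cuts} cut $\{w<a\}$ into the {\bf pieces}
\[
   \{a-(k+1)T\le w<a-kT\},\qquad k\ge0 .
\]
Call a piece {\bf heavy} if its Gaussian area is at least $\frac14$, and {\bf light} otherwise.

We claim that the total Gaussian area of the light pieces tends to $0$, uniformly over the good times. If not, then along some sequence of good times there are unions of light pieces whose Gaussian areas lie in $[c,\frac12]$, where $c>0$. By~\eqref{cuts} and Allard's compactness theorem, these unions converge to an $F$-stationary integral varifold with Gaussian area in $[c,\frac12]$. This contradicts~\eqref{area-ratios}.

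Let $U\subset\RR$ be the set of all values taken by $w$ on heavy pieces at good times. Fix a smooth function $\beta:\RR\to[0,1]$ that is $1$ on $[-1,1]$ and that is supported in $[-2,2]$. Let $K\ge1$ be a constant, and for $b\in U$, let
\[
   \Psi_b(w)=\beta\left(\frac{w-b}{KT}\right).
\]
For large $L$, this function is supported in $\{w\le W\}$. By~\eqref{evolution} and~\eqref{energy}, the oscillation of $\int\Psi_b(w)\rho$ over $I$ is at most $C/K+o(1)$. Fix $K$ so that this is less than $\frac18$ for large $L$.

At some time in $I$, we have $\int\Psi_b(w)\rho\ge\frac14$. Thus at the initial time of $I$, the set $\{|w-b|\le2KT\}$ has Gaussian area at least $\frac18$. This is true for every $b\in U$, so $U$ is covered by at most $8(\Theta+1)$ intervals of length $8KT$.

Consequently, there is a smooth function $\Psi$, depending on $L$, such that
\begin{gather*}
   0\le\Psi\le CT,\qquad 0\le\Psi'\le1,\qquad|\Psi''|\le C/T,\\
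   \Psi'=1\ \text{on $U$},\qquad \Psi'=0\ \text{on $[W,\infty)$}.
\end{gather*}
(Let $\Psi'$ be a mollification at scale $T$ of the characteristic function of the $T$-neighborhood of $U$.) By the claim, $\int(1-\Psi'(w))\rho\to0$ uniformly over the good times.

{\bf Step 4}: The eigenvalue bound.
Choose good times $\tau^-<\tau^+$ with $\tau^+-\tau^-=(1-o(1))T$. By Steps~1 and~3, the varifolds
\[
   V_L=\frac1T\int_{\tau^-}^{\tau^+}\Psi'(w)\,|\widetilde\Gamma(\tau)|\,d\tau
\]
converge to $V$. By~\eqref{energy}, the second fundamental forms are locally bounded in $L^2$ with respect to $V_L$.

Consider Hutchinson's integration by parts formula~\cite{Hutchinson}, which defines the second fundamental form of a varifold. The weight $\Psi'(w)$ contributes an error to that formula that is bounded by a constant times
\[
   \frac1T\int_I\int|\Psi''(w)|\,|\nabla w|\,\rho\le\frac CT .
\]
Thus the weak limit of the second fundamental forms is the generalized second fundamental form of $V$, which on $\reg V$ is the classical one. By lower semicontinuity, if $\zeta\in C^1_c(\RR^{m+1}\setminus\sing V)$, then
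\begin{equation}\label{lsc}
  \int|A|^2\zeta^2\rho\,d\|V\|\le
  \liminf\frac1T\int_{\tau^-}^{\tau^+}\!\!\int\Psi'(w)|A|^2\zeta^2\rho .
\end{equation}

The function $\Psi(w)/T$ is bounded. At good times, its gradient tends to $0$ in $L^1(\rho)$. Hence the weighted varifolds $T^{-1}\Psi(w)\,|\widetilde\Gamma(\tau^\pm)|$ converge to $F$-stationary varifolds $V^\pm\le CV$.

Now integrate~\eqref{evolution} from $\tau^-$ to $\tau^+$ and divide by $T$. The last two integrals in~\eqref{evolution} contribute $o(1)$, by~\eqref{energy} and~\eqref{errors}. Using~\eqref{lsc}, we obtain
\begin{equation}\label{limit-inequality}
  \int\left(|A|^2\zeta^2-|\nabla\zeta|^2\right)\rho\,d\|V\|
  \le\int\zeta^2\rho\,d\|V^+\|-\int\zeta^2\rho\,d\|V^-\| .
\end{equation}
The same computation with $\zeta\equiv1$ gives
\begin{equation}\label{total-growth}
   F(V^+)-F(V^-)\le\kappa\Theta/\theta .
\end{equation}

Since $V^+\le CV$, inequality~\eqref{limit-inequality} shows that $\mu(V)<\infty$. By Step~2 and Theorem~\ref{regularity-theorem}, $V=q|\Sigma|$ for a connected shrinker $\Sigma$. By the constancy theorem, $V^\pm=c^\pm V$ for constants $c^\pm$. Since $F(V)=\Theta$, inequality~\eqref{total-growth} says that $c^+-c^-\le\kappa/\theta$. Thus $\mu(\Sigma)\le\kappa/\theta+\frac12$ by~\eqref{limit-inequality}.
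\end{proof}

\section{Generic Level Sets}\label{generic-section}

Theorem~\ref{main-theorem} is the case $E=\RR$, $\theta=1$ of the following result. Indeed, if the rescaled flow converges to $V$ along a sequence of times, then the corresponding tangent flow is $\sqrt{-t}\,V$ for $t<0$.

\begin{theorem}\label{generic-theorem}
Let $f$ be as in Theorem~\ref{main-theorem}. For almost every $s$, there is an integral Brakke flow $\Mm$ starting from $f^{-1}(s)$ whose spacetime support is the level set flow of $f^{-1}(s)$, and that has the following property. Rescale $\Mm$ about any point of its support with $t>0$, and let $E$ be any set of upper density at least $\theta>0$. Then, along some sequence of times in $E$ tending to infinity, $\widetilde\Mm(\tau)$ converges to a multiple of a connected shrinker $\Sigma\subset\RR^{n+1}$ with
\[
   \mu(\Sigma)\le\frac{n+3}{2\theta}+\frac12
   \qquad\text{and}\qquad
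   F(\Sigma)\le\frac{C(n)}\theta .
\]
\end{theorem}

\begin{proof}
By Sard's theorem, it suffices to consider values $s$ in the interior of a compact interval $J$ of regular values of $f$. Let $u_0=\chi\circ f$. Here $\chi$ is a smooth, nondecreasing function that is the identity on $J$, and $\chi'$ is supported in a slightly larger compact interval of regular values. Thus $u_0$ is constant outside a compact set.

Let $u$ be the solution of the level set equation with initial value $u_0$~\cite{CGG,ES1}. Then $\{u=s\}$ is the level set flow of $f^{-1}(s)$. It is also the biggest weak set flow starting from that hypersurface~\cite[\S8]{HW}.

{\bf Step 1}: Approximation by marked flows.
By~\cite[\S4]{ES1}, for each $\eps\in(0,1)$ the equation
\[
  \partial_tu^\eps=\left(\delta_{ij}-\frac{u^\eps_iu^\eps_j}{|Du^\eps|^2+\eps^2}\right)u^\eps_{ij},
  \qquad u^\eps(\cdot,0)=u_0
\]
has a smooth, bounded solution. Furthermore, $(|Du^\eps|^2+\eps^2)^{1/2}$ is bounded by a constant $\Lambda$ independent of $\eps$, and $u^\eps\to u$ locally uniformly as $\eps\to0$. The graphs
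\[
  \Gamma^{\eps,s}(t)=\{(x,z)\in\RR^{n+1}\times\RR:\ u^\eps(x,t)-\eps z=s\}
\]
move by mean curvature. The vertical component $\nu_z$ of the upward unit normal solves the Jacobi equation, so
\[
   \phi=\frac\Lambda\eps\,\nu_z=\frac\Lambda{(|Du^\eps|^2+\eps^2)^{1/2}}\ge1
\]
makes $\Gamma^{\eps,s}$ a marked flow of dimension $m=n+1$.

The horizontal slices of $\Gamma^{\eps,s}(0)$ are, with at most two exceptions, empty or members of a fixed compact family of smooth closed hypersurfaces. By the coarea formula, the area ratios of $\Gamma^{\eps,s}(0)$ are therefore bounded independently of $\eps$. By monotonicity, the same is true at all later times.

For fixed $\eps$ and $t$, the graphs $\Gamma^{\eps,s}(t)$, $s\in\RR$, foliate $\RR^{n+2}$. Writing $X=(x,z)$, the coarea formula gives
\[
  \int_\RR\int_0^\infty\int_{\Gamma^{\eps,s}(t)}\phi\,e^{-|X|-t}\,d\Hh^m\,dt\,ds
  =\Lambda\int_{\RR^{n+2}}e^{-|X|}\,dX .
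\]
By Fatou's lemma, for almost every $s$ there is a sequence $\eps_i\to0$ such that the flows $\Gamma_i=\Gamma^{\eps_i,s}$ satisfy
\begin{equation}\label{volume-bound}
  \sup_i\int_0^\infty\int_{\Gamma_i(t)}\phi_i\,e^{-|X|-t}<\infty .
\end{equation}
Fix such an $s$. Since $u$ has only countably many local extreme values, we may assume that $s$ is not one of them.

{\bf Step 2}: The limit flow.
After passing to a subsequence, the $\Gamma_i$ converge to an integral Brakke flow $\mathcal N$ starting from $f^{-1}(s)\times\RR$~\cite[\S7]{Ilm94}. By~\eqref{volume-bound}, $\nu_z\to0$ in $L^1_{\rm loc}$. Thus for almost every $t$, the vertical direction is tangent to $\mathcal N(t)$ almost everywhere. The mean curvature of an integral varifold is normal to it, so the first variation formula shows that $\mathcal N(t)$ is invariant under vertical translations. Hence, except at countably many times, $\mathcal N(t)=\Mm(t)\times\RR$, where $\Mm$ is an integral Brakke flow in $\RR^{n+1}$ starting from $f^{-1}(s)$; see~\cite[\S8]{Ilm94}.

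Since $u^{\eps_i}\to u$, the support of $\Mm$ lies in $\{u=s\}$. Conversely, suppose that $u(x_0,t_0)=s$ and $t_0>0$. Then $u-s$ changes sign in every neighborhood of $(x_0,t_0)$, so $((x_0,0),t_0)$ is a limit of points of the flows $\Gamma_i$. By upper semicontinuity of Gaussian density, it lies in the support of $\mathcal N$. Thus the support of $\Mm$ is $\{u=s\}$.

{\bf Step 3}: The blow-ups.
Rescale about a point $((x_0,0),t_0)$ of the support of $\mathcal N$ with $t_0>0$. The rescaled area element carries a factor $e^{m\tau/2}$, and $d\tau=e^\tau dt$. Thus~\eqref{volume-bound} implies~\eqref{growth} with
\[
   \kappa=\frac m2+1=\frac{n+3}2 .
\]
The constant $C$ in~\eqref{growth} depends on the flow and on the point, but $\kappa$ does not.

Remove from $E$ the countably many times at which $\widetilde{\mathcal N}$ is not $\widetilde\Mm\times\RR$, and apply Theorem~\ref{jacobi-theorem}. The resulting shrinker is invariant under vertical translations, so it has the form $\Sigma\times\RR$. Its singular set has dimension at most $m-7$, so the singular set of $\Sigma$ has dimension at most $n-7$. Thus $\Sigma$ is a connected shrinker in $\RR^{n+1}$, and $\widetilde\Mm$ converges to a multiple of it. Using test functions that are independent of $z$ (and cut off at large $|z|$), we see that
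\[
   \mu(\Sigma)\le\mu(\Sigma\times\RR)\le\frac{n+3}{2\theta}+\frac12 .
\]
The bound on $F(\Sigma)$ now follows from Theorem~\ref{area-theorem}.
\end{proof}

\begin{remark}
The supports of convergent integral Brakke flows converge in the Kuratowski sense. Hence Theorem~\ref{generic-theorem} has a purely set-theoretic consequence. At every point of a generic level set flow, some sequence of parabolic dilates converges at negative times to $\sqrt{-t}\,\overline\Sigma$, where $\Sigma$ belongs to the compact family $\{\mu\le(n+4)/2\}$ of Corollary~\ref{compactness-corollary}.
\end{remark}

\end{document}
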